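\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\hmu}{\widehat{\mu}}

\title{{\bf On the measures of maximal entropy\\ of rational surface maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Guedj's conjecture on cohomologically hyperbolic maps is false in dimension two. We give explicit algebraically stable maps of $\Pp^2$, of degree $3$ and topological degree $2$, which have no invariant measure of entropy $\log 3$. On the other hand, we prove that a rational surface map with dynamical degrees $d_1>d_2$ has at most one invariant measure of entropy $\log d_1$, and that this measure is mixing. No stability, energy or integrability condition is needed. The same conclusion holds for algebraically stable cohomologically hyperbolic maps of $\Pp^k$.
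\end{abstract}

Keywords: rational maps, entropy, Green currents.

Classification: 37F80, 32H50, 37A35.

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $k$, with the K\"ahler form $\omega$ induced by a projective embedding. Let $f:X\dashrightarrow X$ be a dominant rational map, with indeterminacy set $I_f$ and dynamical degrees $d_0,\dots,d_k$ (see Section \ref{reminders}). An invariant measure is a probability $\mu$ such that $\mu(I_f)=0$ and $f_*\mu=\mu$.

We assume that $f$ is cohomologically hyperbolic: one degree $\lambda=d_s$ is strictly larger than the others. Every invariant measure has entropy $h(\mu)\le\log\lambda$ (see \cite{Gr}, \cite{DS} and \cite{Gu1}). As in \cite{DT}, we say that $\mu$ has \emph{maximal entropy} when equality holds.

V. Guedj conjectured that such a measure always exists, and that it is unique, mixing and hyperbolic (\cite{Gu1}, Conjecture 3.2). H. de Th\'elin \cite{DT} proved the hyperbolicity for \emph{adapted} measures, those which integrate the logarithm of the distance to the critical and indeterminacy sets. The conjecture is known when $s=k$ (see \cite{Gu2} and \cite{DNT}), so we suppose that $s<k$.

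Surfaces with $d_1>d_2$ form the first remaining case and the most studied one. The measure has been constructed for H\'enon maps \cite{BLS}, and under energy conditions for birational maps (\cite{BD}, \cite{Du}) and for non-invertible maps, in the work of J. Diller, R. Dujardin and V. Guedj (\cite{DDG1}, \cite{DDG2}, \cite{DDG3}). The purpose of this article is to decide the existence and uniqueness statements of the conjecture for surfaces. The first one is false:

\begin{theorem}\label{example}
Let $R_\theta$ be the linear rotation of $\Cc^2$ with real angle $\theta$, and let $f_\theta$ be the rational map of $\Pp^2$ given by
$$f_\theta(x,y)=R_\theta\Big(x,\ y+\frac{y^2}{x^2}\Big).$$
If $\theta/\pi$ is irrational, then $\deg f_\theta^n=3^n$ for all $n$, so that $d_1=3$, and $d_2=2$. Suppose moreover that
\begin{equation}\label{liouville}
\operatorname{dist}(q\theta,\pi\Zz)<\exp(-\exp(4^q))\quad\text{for infinitely many integers } q\ge1.
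\end{equation}
Then $3^{-m}(f_\theta^m)_*\omega$ converges to the current of integration on the line at infinity, and $f_\theta$ has no invariant measure of entropy $\log 3$.
\end{theorem}

These angles form a dense $G_\delta$ subset of $\Rr$. The theorem excludes all invariant measures, adapted or not. We do not compute the topological entropy of $f_\theta$; the conjecture fails whatever its value.

Liouville rotations on an invariant line were used by C. Favre \cite{Fa}, J. Diller and V. Guedj \cite{DG} and X. Buff \cite{Bf} to obtain birational maps with irregular Green functions. We take from these works the idea of approaching, very fast, parameters where the degree drops. In our example the invariant line is also the image of one of its own points, which cannot happen for a birational map. This is what allows the line to absorb the whole Green current.

To pass from the Green current to invariant measures, we need to identify the measures of maximal entropy without assuming anything about them. This is our second result.

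\begin{theorem}\label{unique}
Suppose that one of the following holds:

a) $X=\Pp^k$ and $f$ is algebraically $s$-stable, that is, $\int (f^n)^*\omega^s\wedge\omega^{k-s}=\lambda^n$ for all $n$;

b) $X$ is a surface and $d_1>d_2$.

\noindent Then $f$ has at most one measure of maximal entropy. If such a measure $\mu$ exists, it is mixing and gives no mass to proper algebraic subsets. In case a), it is the limit of
$$\mu_{m,n}=\lambda^{-m-n}\,(f^m)_*\big((f^{m+n})^*\omega^s\wedge\omega^{k-s}\big)$$
as $m$ and $n$ tend to infinity.
\end{theorem}

The closest earlier result is due to M. Luo and Q. Zhou \cite{LZ}. They prove uniqueness among adapted measures in case a) and for algebraically stable surface maps. For these measures they also obtain the Bernoulli property and the equidistribution of periodic points, which we do not consider. Their proof uses symbolic codings that come from Pesin theory. Theorem \ref{unique} removes the integrability hypothesis and, for surfaces, the stability hypothesis. For instance, the measures of maximal entropy obtained in \cite{Du}, \cite{DDG3} and \cite{DTV} are unique among all invariant measures.

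Pesin theory is not available for a measure that is not adapted. We replace it by a property of isolation: the orbits that follow a typical orbit never touch $I_f$, nor the boundary of a suitable partition. This rests on the volume argument of M. Gromov \cite{Gr} and on an idea of J. Buzzi \cite{Bz}, that measures of large entropy do not see boundaries of small entropy. Isolation lets us perturb orbits at many times without decreasing their number, and the perturbed orbits can be counted with currents.

The text is organized as follows. Section 1 contains reminders and three estimates on rational maps. In Section 2 we deduce Theorem \ref{example} from case a) of Theorem \ref{unique}. Section 3 proves the isolation property, and Section 4 treats the perturbation of orbits. Section 5 proves case a) of Theorem \ref{unique}, and the last section proves case b).

\section{Reminders on rational maps}\label{reminders}

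Positivity of forms and currents is meant in the weak sense. The mass of a positive $(q,q)$-current is $\|S\|=\int S\wedge\omega^{k-q}$. The pull-back by $f$ of a smooth form is a form with $L^1$ coefficients. We put $\delta_q(f)=\|f^*\omega^q\|$ and $d_q=\lim\delta_q(f^n)^{1/n}$.

Let $S$ be a positive closed $(q,q)$-current. By a theorem of T.-C. Dinh and N. Sibony \cite{DS}, its pull-back on the Zariski open set where $f$ is a local biholomorphism extends by zero to a positive closed current of mass at most $c_X\delta_q(f)\|S\|$. The constant $c_X$ depends only on $(X,\omega)$.

In both cases of Theorem \ref{unique} we have $\delta_s(f^n)=O(\lambda^n)$; for surfaces this is the main theorem of \cite{BFJ}. We fix $\kappa<1$ such that $d_q<\kappa\lambda$ for all $q\ne s$.

For an interval of integers $I=[a,a']$, put $|I|=a'-a$. Let $\Gamma_I\subset X^I$ be the closure of the set of orbit segments $(y_a,\dots,y_{a'})$. It is an irreducible variety of dimension $k$. We write $\omega_j$ for the pull-back of $\omega$ by the $j$-th coordinate, and similarly for other forms and functions. We set
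$$\Omega_I=\sum_{j\in I}\omega_j,\qquad d_I(y,y')=\max_{j\in I}d(y_j,y'_j),$$
where $d$ is the Riemannian distance of $X$.

\begin{lemma}\label{degrees}
There is $C>0$ such that, for every $I$ and all $j_1\le\dots\le j_k$ in $I$,
$$\int_{\Gamma_I}\omega_{j_1}\wedge\dots\wedge\omega_{j_k}\le C\lambda^{|I|}\kappa^{|I|-\Delta},\qquad\text{where }\Delta=j_{k-s+1}-j_{k-s}.$$
\end{lemma}

\begin{proof}
The integral is the mass of $(f^{j_1-a})^*\big(\omega\wedge(f^{j_2-j_1})^*(\omega\wedge\cdots)\big)$ on a Zariski open set. It is thus at most
$$C\,\delta_k(f^{j_1-a})\,\delta_{k-1}(f^{j_2-j_1})\cdots\delta_1(f^{j_k-j_{k-1}}).$$
The factor of index $s$ is $O(\lambda^\Delta)$. For the others we use $\delta_q(f^n)=O((\kappa\lambda)^n)$, and we note that $\kappa\lambda>d_0=1$.
\end{proof}

The next lemma counts the orbits that meet a given set at a given time. Fix $0<\epsilon<1$. For $V\subset X^I$, $c\in I$ and $E\subset X$, let $\mathbf N(V,c,E)$ be the largest cardinality of a subset of $\{y\in V:y_c\in E\}$ which is $\epsilon$-separated for $d_I$. We denote by $S(z,t)$ the sphere of centre $z$ and radius $t$. A \emph{hypersurface} of $X$ will be a proper subset cut out by one homogeneous polynomial.

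\begin{lemma}\label{boundary}
Let $V\subset X^I$ be an algebraic set of pure dimension $p$, with $1\le p\le k$. Suppose that, for some $D>0$ and $0<\sigma\le1$,
$$\int_V\Omega_I^p\le D,\qquad\int_V\omega_c\wedge\Omega_I^{p-1}\le\sigma^{2k}D.$$

1) For every $z\in X$, the function $t\mapsto\mathbf N(V,c,S(z,t))$ is bounded by a function of integral at most $C_\epsilon\sigma D$.

2) If $Z$ is a hypersurface and no component of $V$ lies in $\{y_c\in Z\}$, then $\mathbf N(V,c,Z)\le C_{\epsilon,Z}\,\sigma D$.
\end{lemma}

\begin{proof}
Give $X^I$ a metric $\sum a_j\omega_j$ with all $a_j\ge1$. In a product of rescaled charts it is uniformly comparable to the Euclidean metric. By Lelong's inequality, an analytic set of pure dimension at most $k$ has volume at least $c_\epsilon>0$ in the ball of radius $\epsilon/2$ around any of its points. The constant does not depend on $I$ or on the $a_j$.

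For 1), take $\Omega'=\Omega_I+\sigma^{-2}\omega_c$. Since $\omega_c\le\Omega_I$, we have $\int_V\Omega'^p\le2^kD$. A separated set in $\{y_c\in S(z,t)\}$ gives disjoint $\Omega'$-balls of radius $\epsilon/2$, contained in $\{|d(y_c,z)-t|\le\sigma\}$. So $c_\epsilon\mathbf N$ is at most the $\Omega'$-volume of $V$ in this set, and we integrate in $t$.

For 2), apply Lelong's inequality to $V\cap\{y_c\in Z\}$. It has pure dimension $p-1$ and volume at most $C_Z\int_V\omega_c\wedge\Omega_I^{p-1}$.
\end{proof}

The last lemma is a form of a classical argument (see \cite{BS} and \cite{Si}). Fix a smooth, closed, strictly positive $(s,s)$-form $\Theta_0$. Let $\Scal(M)$ be the set of smooth positive closed forms which are cohomologous to $\Theta_0$ and have $C^2$ norm at most $M$. For $\ell=m+n$, put
$$\nu_{m,n}=\lambda^{-\ell}(f^m)_*\big((f^\ell)^*\Theta_0\wedge\omega^{k-s}\big).$$
We call a sequence of pairs $(m,n)$, with $m,n\to\infty$, \emph{convergent} if $\nu_{m,n}$ tends to a measure $\nu$ and $\lambda^{-\ell}(f^\ell)^*\Theta_0$ tends to a current $T$. The masses are bounded, so every sequence has a convergent subsequence.

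\begin{lemma}\label{closed}
Consider a convergent sequence, a smooth function $\phi:X\to[0,1]$, and forms $\Theta\in\Scal(M)$ which may vary along the sequence. Then every cluster value $\Psi$ of $\lambda^{-\ell}(\phi\circ f^m)(f^\ell)^*\Theta$ is closed and satisfies $0\le\Psi\le T$ and $\|\Psi\|=\nu(\phi)$.
\end{lemma}

\begin{proof}
By Hodge theory, $\Theta-\Theta_0=dd^c\Upsilon$ with $\Upsilon$ uniformly bounded. We use Stokes' formula on a desingularization of $\Gamma_{[0,\ell]}$. On a fixed test form, $(f^\ell)^*dd^c\Upsilon$ is $O(\delta_{s-1}(f^\ell))$. Hence $\lambda^{-\ell}(f^\ell)^*\Theta\to T$, and $\Psi\le T$. By Lemma \ref{degrees},
$$\Big|\int\phi_m\,dd^c\Upsilon_\ell\wedge\omega_0^{k-s}\Big|\le C\int\omega_0^{k-s}\wedge\omega_m\wedge\omega_\ell^{s-1}\le C\lambda^\ell\kappa^n,$$
which gives the mass. Finally, by the Cauchy--Schwarz inequality, the integral of $d\phi_m\wedge\Theta_\ell$ against a test form in the coordinate $y_0$ is at most
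$$C\Big(\int\omega_0^{k-s-1}\wedge\omega_m\wedge\omega_\ell^s\Big)^{1/2}\Big(\int\omega_0^{k-s}\wedge\omega_\ell^s\Big)^{1/2}\le C\lambda^\ell\kappa^{m/2}.$$
So $\Psi$ is closed.
\end{proof}

\section{Proof of Theorem \ref{example}}

In this section we admit case a) of Theorem \ref{unique}. In homogeneous coordinates $[x:y:t]$ we have $f_\theta=R_\theta\circ f_0$ with
$$f_0=[x^3:x^2y+y^2t:x^2t].$$
The indeterminacy points are $[0:0:1]$ and $p=[0:1:0]$. The map $f_0$ is the identity on the line $L_\infty=\{t=0\}$ outside $p$. It preserves $x/t$, so it contracts only the line $\{x=0\}$, which goes to $p$. Under $f_\theta$ this line goes to $R_\theta p$, then to $R_\theta^2p$, and so on along $L_\infty$.

Recall that the degree of a composition drops exactly when a curve is contracted to an indeterminacy point (see \cite{Si}). Thus $\deg f_\theta^n=3^n$ if $\theta/\pi$ is irrational, while
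\begin{equation}\label{drop}
\deg f_\theta^{q+1}\le3^{q+1}-1\quad\text{if }q\theta\in\pi\Zz.
\end{equation}

For $z\in\Cc^2$, write $R_\theta^{-1}z=(x,w)$ and let $y_1,y_2$ be the roots of
$$y^2+x^2y-x^2w=0.$$
We call $z_i=(x,y_i)$ the preimages of $z$. They are its true preimages when $z$ is generic, so $d_2=2$. The operator
$$\Lambda_\theta v(z)=\tfrac13\big(v(z_1)+v(z_2)\big)$$
is monotone, preserves the continuous psh functions on $\Cc^2$, and satisfies $\Lambda_\theta1=2/3$. Let $u=\frac12\log(1+\|z\|^2)$, so that $\omega=dd^cu$. On $\Cc^2$ we have
\begin{equation}\label{potential}
dd^c\Lambda_\theta^mu=3^{-m}(f_\theta^m)_*\omega.
\end{equation}
Indeed the two currents agree on a Zariski open set and neither charges a curve.

Put $A=\max(1,|x|)$. Jensen's formula on the circle $|y|=A$ gives
$$\max(A,|y_1|)\max(A,|y_2|)\le A^2+A|x|^2+|x|^2|w|\le3e^{3u(z)}.$$
Hence $u(z_1)+u(z_2)\le3u(z)+\log9$, and $\Lambda_\theta(u+3)\le u+3$. The sequence $\Lambda_\theta^m(u+3)$ therefore decreases, and
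\begin{equation}\label{growth}
0\le\Lambda_\theta^mu\le u+3.
\end{equation}

\begin{lemma}\label{rational}
If $q\theta\in\pi\Zz$ and $m=q(q+1)3^{q+1}$, then $\Lambda_\theta^mu\le e^{-q}(u+9)$.
\end{lemma}

\begin{proof}
Put $v=\Lambda_\theta^{q+1}u$ and $a=1-3^{-q-1}$. By \eqref{growth}, $\omega+dd^c(v-u)$ is a positive closed current of mass $1$ on $\Pp^2$. By \eqref{drop} and \eqref{potential}, its mass in $\Cc^2$ is at most $a$. So it dominates $(1-a)[L_\infty]$, which implies that $v-au$ is bounded above.

The maximum of $v$ on the ball of radius $r$ is convex in $\log r$ and is at most $4$ for $r=1$. It follows that $v\le au+4$. Since $a\ge8/9$,
$$\Lambda_\theta^{q+1}(u+9)\le au+4+9(2/3)^2\le a(u+9).$$
We iterate this inequality $q3^{q+1}$ times.
\end{proof}

Now let $\theta$ satisfy \eqref{liouville}, and let $z$ stay in a fixed ball of $\Cc^2$. Take a large $q$ as in \eqref{liouville}, the integer $m$ of the lemma, and $\theta'\in\frac\pi q\Zz$ such that
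$$e_0:=|\theta-\theta'|<\exp(-\exp(4^q)).$$
By \eqref{growth}, the preimages of $z$ of order at most $m$, for both angles, have norm at most $B=\exp(C3^m)$.

Consider two points of norm at most $B$, at distance at most $e$, where $e_0\le e\le1$. Use the angle $\theta$ for one and $\theta'$ for the other. The discriminants $x^4+4x^2w$ differ by at most $CB^4e$. So the preimages can be paired at distance at most $CB^2\sqrt e$. By induction, the preimages of $z$ of order $j\le m$ for the two angles can be paired at distance at most $(CB^2)^2e_0^{2^{-j}}$. This bound stays below $1$, because $2^m\log B=O(6^m)$ and $m=o(4^q)$.

As $u$ is $1$-Lipschitz, we obtain
$$\Lambda_\theta^mu(z)\le\Lambda_{\theta'}^mu(z)+(2/3)^m\le e^{-q}(u(z)+9)+(2/3)^m.$$
By the monotonicity of $\Lambda_\theta^m(u+3)$, the whole sequence $\Lambda_\theta^mu$ tends to $0$ locally uniformly in $\Cc^2$. The currents $3^{-m}(f_\theta^m)_*\omega$ have mass $1$, so \eqref{potential} shows that they converge to $[L_\infty]$.

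Finally, let $\chi\ge0$ be smooth with compact support in $\Cc^2$. The current $T_n=3^{-n}(f_\theta^n)^*\omega$ is positive, closed and of mass $1$. Hence
$$\mu_{m,n}(\chi)\le\int\chi\,dd^c\Lambda_\theta^mu\wedge T_n=\int\Lambda_\theta^mu\;dd^c\chi\wedge T_n\le C_\chi\sup_{\operatorname{supp}\chi}\Lambda_\theta^mu.$$
So every cluster value of $\mu_{m,n}$ is carried by $L_\infty$. By Theorem \ref{unique}, a measure of entropy $\log3$ would be the limit of $\mu_{m,n}$ and would give no mass to $L_\infty$. There is thus no such measure. \qed

\section{Isolation of typical orbits}\label{isolation}

From now on, $\mu$ is an ergodic invariant measure of entropy $\log\lambda$. Its natural extension $\hmu$ lives on
$$\hX=\{\hx=(x_j)\in(X\setminus I_f)^\Zz:\ f(x_j)=x_{j+1}\}.$$
It is ergodic for the shift $\hf$. We need a version of the Brin--Katok estimate which is uniform in the time interval.

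\begin{lemma}\label{bowen}
For every $\eta>0$ there are $r>0$ and Borel sets $G_n\subset\hX$ with the following properties. Almost every point lies in $G_n$ for all large $n$. For all $I\subset[-n,n]$ and $y\in X^I$,
$$\hmu\{\hx\in G_n:\ d_I(\hx,y)\le r\}\le\lambda^{-|I|}e^{\eta n}.$$
\end{lemma}

\begin{proof}
Take a finite partition $\Qcal$ of $X$, with boundary of measure zero, such that $h(\mu,\Qcal)>\log\lambda-\eta/8$. Let $g_p\ge0$ be the conditional information of $\Qcal(x_0)$ given $\Qcal(x_{-1}),\dots,\Qcal(x_{-p})$. It converges almost everywhere to a function of integral $h(\mu,\Qcal)$. So $g=\inf_{p\ge p_0}g_p$ has integral greater than $\log\lambda-\eta/8$ if $p_0$ is large.

The $\Qcal$-cylinder of $\hx$ over $I=[a,a']$ has measure
$$\exp\Big(-\sum_{j\in I}g_{j-a}(\hf^j\hx)\Big)\le\exp\Big(-\sum_{j=a+p_0}^{a'}g(\hf^j\hx)\Big).$$
By Birkhoff's theorem, for almost every $\hx$ and large $n$, this is at most $\lambda^{-|I|}e^{\eta n/2}$ for all $I\subset[-n,n]$. If $r$ is small, Birkhoff's theorem also shows that, for large $n$, at most $\eta n/(2\log\#\Qcal)$ of the points $x_{-n},\dots,x_n$ are within $2r$ of the boundary of $\Qcal$.

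Let $G_n$ be the set where both bounds hold. Two points of $G_n$ in the same $d_I$-ball of radius $r$ lie in the same elements of $\Qcal$, except at the exceptional times of the first one. So the set in the statement is covered by at most $e^{\eta n/2}$ of these cylinders.
\end{proof}

Put $b=\frac1{5k}\log\frac1\kappa$. Fix $\epsilon>0$ such that the lemma holds with $\eta=b/5$ and $r=3\epsilon$, and such that closed balls of radius $3\epsilon$ lie in charts. Every small enough $\epsilon$ will do.

Cover $X$ by finitely many balls $B(z_i,\epsilon/4)$. A choice of radii $t_i\in(\epsilon/4,\epsilon/2)$ defines a \emph{boundary} and \emph{cells}:
$$\partial=\bigcup_iS(z_i,t_i),\qquad P_i=B(z_i,t_i)\setminus\Big(\partial\cup\bigcup_{j<i}B(z_j,t_j)\Big).$$
The cells are disjoint open sets of diameter at most $\epsilon$, and their union is $X\setminus\partial$.

On $\Gamma_{[-j,j]}$, a product of forms $\omega_i$ which contains $\omega_0$ has $\Delta\le j$. By Lemma \ref{degrees}, Lemma \ref{boundary} applies with $D=Cj^k\lambda^{2j}$ and $\sigma=\kappa^{j/2k}$. The Borel--Cantelli lemma then shows that, for almost every choice of radii and for every hypersurface $Z$,
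\begin{equation}\label{thin}
\mathbf N(\Gamma_{[-j,j]},0,\partial\cup Z)\le\lambda^{2j}e^{-bj}\quad\text{for all large }j.
\end{equation}
We fix such radii. Let $Z$ be any hypersurface containing $I_f$, and put $\Sigma=\partial\cup Z$.

We say that $\hx$ is \emph{$(c,j)$-isolated} if every $y\in\Gamma_{[c-j,c+j]}$ with $d_{[c-j,c+j]}(y,\hx)\le2\epsilon$ satisfies $y_c\notin\Sigma$. We say that $\hx$ is \emph{$J$-regular} if it is $(c,j)$-isolated whenever $j\ge J$ and $|c|\le3j$.

\begin{proposition}\label{regular}
Almost every $\hx$ is $J$-regular for some $J$. In particular, $\mu$ gives no mass to proper algebraic subsets.
\end{proposition}

\begin{proof}
By \eqref{thin}, the points which are not $(c,j)$-isolated are covered by $\lambda^{2j}e^{-bj}$ balls of radius $3\epsilon$ for $d_{[c-j,c+j]}$. By Lemma \ref{bowen}, the set of points of $G_{4j}$ which fail to be $(c,j)$-isolated for some $|c|\le3j$ has measure at most $(6j+1)e^{-bj/5}$. This is summable in $j$, which proves the first statement. Taking $y=\hx$ in the definition gives $\mu(Z)=0$, and $Z$ can contain any given proper algebraic subset.
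\end{proof}

We next show that isolation survives one small jump. Let $\Mcal\subset\hX$ be a compact set of $J$-regular points. Its measure can be taken as close to $1$ as we wish, by taking $J$ large. Consider all the points $y_c$, where
$$|c|\le3J,\qquad y\in\Gamma_{[c-J,c+J]},\qquad d_{[c-J,c+J]}(y,\hx)\le2\epsilon\ \text{ for some }\hx\in\Mcal.$$
They form a compact set disjoint from $\Sigma$. Let $2\rho$ be its distance to $\Sigma$. Let $K=K(\Mcal,J)$ be the compact subset obtained with $c=0$, and let $W$ be an open neighbourhood of $K$, relatively compact in $X\setminus\Sigma$.

\begin{lemma}\label{jump}
There is $\tau\in(0,\rho)$ with the following property. Let $\hx\in\Mcal$ and let $y\in\Gamma_{[-4J,-1]}\times\Gamma_{[0,4J]}$ satisfy $d_{[-4J,4J]}(y,\hx)\le2\epsilon$. Suppose that $d(y_c,\Sigma)\ge\rho$ for $|c|\le3J$ and that $d(f(y_{-1}),y_0)\le\tau$. Then $d(y_c,\Sigma)>\rho$ for $|c|\le3J$, and $y_0\in W$.
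\end{lemma}

\begin{proof}
Otherwise, compactness gives a counterexample with $\tau=0$. Since $I_f\subset\Sigma$, its restriction to $[-3J,3J]$ is a true orbit. For $|c|\le3J$, the interval $[c-J,c+J]$ lies in $[-3J,3J]$, in $[-4J,-1]$ or in $[0,4J]$. In each case the restriction of $y$ belongs to $\Gamma_{[c-J,c+J]}$. So $d(y_c,\Sigma)\ge2\rho$ and $y_0\in K$, a contradiction.
\end{proof}

\section{Perturbation of orbits}\label{perturbation}

We first convert the entropy of $\mu$ into many solutions of one system of $k$ equations. We then show that these solutions persist when jumps are inserted.

\subsection{Construction of the solutions}

Let $N_0$ be a large even integer and $N=3N_0$. Put $I^-=[0,N_0]$ and $I^+=[2N_0,N]$. The \emph{end times} are the elements of $E^-=[0,N_0/2]$ and $E^+=[N-N_0/2,N]$. Given times $j_1\le\dots\le j_k$ in $[0,N]$ and hyperplanes $H_1,\dots,H_k$, we consider the equations $y_{j_l}\in H_l$. Let $F$ be their set of solutions in $\Gamma_{[0,N]}$.

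We take the hyperplanes generic. By Bertini's theorem, any subfamily of these equations then cuts each $\Gamma_I$ on which it makes sense, and each subset $\{y_c\in Z\}$ of $\Gamma_I$, in the expected dimension. In particular $\#F\le C\lambda^N\kappa^{N-\Delta}$, by Lemma \ref{degrees}.

\begin{lemma}\label{slices}
Let $\delta>0$ and $0<\eta'\le b$. If $N_0$ is large, then for every Borel set $G$ with $\hmu(G)\ge\delta$ there are times $j_l$, generic hyperplanes $H_l$, a second system of cells with boundary $\partial'$, and a set $F^*\subset F$ such that:

1) The first $k-s$ times lie in $E^-$ and the last $s$ lie in $E^+$. We denote by $V^\pm\subset\Gamma_{I^\pm}$ the sets defined by the corresponding equations.

2) $\#F^*\ge\lambda^Ne^{-2\eta'N}$.

3) For each $y\in F^*$ there is $\hx=\hx(y)\in G$ with $d_{[0,N]}(y,\hx)\le\epsilon$ and with the following property: if $y'\in V^\pm$ and $d_{I^\pm}(y',\hx)\le2\epsilon$, then $y'_c\notin\partial'\cup Z$ for all $c\in E^\pm$.
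\end{lemma}

\begin{proof}
We use a theorem of H. Alexander, B. A. Taylor and J. L. Ullman \cite{ATU}. If an analytic curve in a Euclidean ball of radius $r$ passes through the centre, then the areas of its coordinate projections, counted without multiplicity, have sum at least $\pi r^2$.

Let $\Pp^{k'}$ be the ambient space of $X$. Consider an algebraic curve in $X^{[0,N]}$ through a point $y$. Identify each $y_j$ with the origin of $\Cc^{k'}\subset\Pp^{k'}$ by a unitary map, apply the theorem with $r\le1$, and average over the orthonormal bases of each factor. For $e$ uniform on the unit sphere and $t$ uniform in the unit disc, the hyperplane $\{\langle z,e\rangle=t\}$ has bounded density with respect to the invariant measure on hyperplanes. So, if a time $j$ and a hyperplane $H$ are drawn uniformly, then with probability at least $cr^2/N$ the curve contains a point $y'$ with $y'_j\in H$ and $d_{[0,N]}(y,y')\le Cr$.

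Let $\epsilon'\le\epsilon$ and $G'_n$ be the radius and the sets given by Lemma \ref{bowen} for $\eta'$. Draw $k$ independent pairs $(j_l,H_l)$. Fewer than $k$ equations define a subset of $\Gamma_{[0,N]}$ which contains a curve through each of its points. We can therefore apply the preceding remark $k$ times. It shows that a given $\hx\in\hX$ is within $\epsilon'$ of $F$ with probability at least $c'N^{-k}$. By Fubini's theorem there is a generic choice such that
$$G^*=\{\hx\in G\cap G_N\cap G'_N:\ d_{[0,N]}(\hx,F)\le\epsilon'\}$$
has measure at least $c''N^{-k}$, with $c''>0$ independent of $N$ and $G$. We reorder the times increasingly. Lemma \ref{bowen} gives $\#F\ge c''N^{-k}\lambda^Ne^{-\eta'N}$. Comparing with the upper bound for $\#F$, we get $N-\Delta\le N/6$ for large $N$. This proves 1).

Let $c\in E^-$. Each term of $\int_{V^-}\omega_c\wedge\Omega_{I^-}^{s-1}$ is bounded by an integral over $\Gamma_{I^-}$ with $k-s+1$ indices in $E^-$, so with $\Delta\le N_0/2$. The same holds for $V^+$, with $s+1$ indices in $E^+$. Thus Lemma \ref{boundary} applies to $V^\pm$ with $D=CN^k\lambda^{N_0}$ and $\sigma=\kappa^{N_0/4k}$. We can choose the radii of $\partial'$ so that
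$$\sum_\pm\sum_{c\in E^\pm}\mathbf N(V^\pm,c,\partial'\cup Z)\le\lambda^{N_0}e^{-bN_0}.$$
By Lemma \ref{bowen}, the points of $G_N$ which do not have the property in 3) have measure at most $e^{-2bN_0/5}$. We remove them from $G^*$, which keeps at least half of its measure. Let $F^*$ be the set of points of $F$ within $\epsilon'$ of what remains. It satisfies 3), and Lemma \ref{bowen} gives 2).
\end{proof}

\subsection{Persistence of the solutions}

A \emph{noise} is a holomorphic family of maps $g:X\setminus\partial\to X$ with $d(g(x),x)\le\tau$. It is parametrized by a connected manifold $\Ncal$ which contains the identity and carries a smooth, compactly supported probability $dg$. We use only the following two kinds.

In case a), $\Ncal$ is a small neighbourhood of the identity in $PGL(k+1,\Cc)$.

In case b), $\Ncal$ is the ball of small radius $r$ in $\Cc^2$, and $dg$ has density $\varrho_r=r^{-4}\varrho(\cdot/r)$ for a fixed radial function $\varrho$. On the cell $P_i$, the map $g$ is the translation by $g$ in a fixed chart around $\overline B(z_i,3\epsilon)$.

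Let $U\subset[N_0+1,2N_0]$ be a non-empty set of times whose mutual distances exceed $8J$. For $\mathbf g=(g_u)\in\Ncal^U$, a \emph{$\mathbf g$-orbit} is a sequence $(y_0,\dots,y_N)$ in $X\setminus I_f$ such that
$$y_c=f(y_{c-1})\ \text{ for }c\notin U,\qquad y_u=g_u(f(y_{u-1}))\ \text{ for }u\in U.$$
Let $F_{\mathbf g}$ be the set of $\mathbf g$-orbits which satisfy the $k$ equations and have $y_u\in W$ for all $u\in U$.

\begin{proposition}\label{persist}
Let $F_U\subset F^*$ be a set of points $y$ such that $\hf^u\hx(y)\in\Mcal$ for all $u\in U$. For almost every $\mathbf g$, there is an injection of $F_U$ into $F_{\mathbf g}$ which moves each point by at most $\epsilon$ for $d_{[0,N]}$.
\end{proposition}

\begin{proof}
Let $y\in F_U$ and $\hx=\hx(y)$. A time $c$ which is not an end time is called \emph{near} if $\operatorname{dist}(c,U)\le3J$, and \emph{far} otherwise. For a far time $c$, put $j=\lceil\operatorname{dist}(c,U)/3\rceil$. Then $J\le j\le N_0/2$, and $[c-j,c+j]$ lies in $[0,N]\setminus U$. The regularity of $\hf^u\hx$ at the nearest $u\in U$ shows that $\hx$ is $(c,j)$-isolated.

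We define open sets $O_c\ni y_c$. At an end time, $O_c$ is the cell of the second system which contains $y_c$, with $Z$ removed. At the other times it is the cell of the first system which contains $y_c$, with $Z$ removed. At near times we also remove the points at distance at most $\rho$ from $\Sigma$. These sets exist and contain $y_c$, by Lemma \ref{slices} and by isolation. Note that $\overline{O_c}\subset\overline B(x_c,2\epsilon)$.

Let $\Vcal$ be the set of $(\mathbf g,y'_0)\in\Ncal^U\times O_0$ such that the $\mathbf g$-orbit $y'$ of $y'_0$ is defined, lies in $\prod O_c$, and satisfies the $k$ equations. It is an analytic subset of an open set, and each of its components has dimension at least $\dim\Ncal^U$.

We claim that the projection $\Vcal\to\Ncal^U$ is proper. Take a sequence in $\Vcal$ whose parameters converge to $\mathbf g\in\Ncal^U$ and whose orbits converge to $y^*\in\prod\overline{O_c}$. On every interval $I$ without a jump, $y^*$ belongs to $\Gamma_I$. On $I^\pm$ it belongs to $V^\pm$. Hence $y^*_c$ is not on the boundary of $O_c$: this follows from Lemma \ref{slices} at end times, from isolation at far times, and from Lemma \ref{jump} at near times. So $y^*_c\in O_c$ for all $c$. In particular $y^*$ avoids $I_f$. Also $f(y^*_{u-1})\notin\partial$ for $u\in U$, because $\tau<\rho$. By continuity $y^*$ is a $\mathbf g$-orbit, and the claim follows.

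The fibres of the projection are compact analytic subsets of a chart, so they are finite. Thus $\Vcal$ has pure dimension and is a branched covering of the connected manifold $\Ncal^U$. Its generic fibre has at least as many points as the fibre over the identity, which contains $F_U\cap\prod O_c$. By Lemma \ref{jump}, the fibre over $\mathbf g$ lies in $F_{\mathbf g}$. Finally, the boxes $\prod O_c$ of two points of $F_U$ are equal or disjoint, and they have diameter at most $\epsilon$. We define the injection box by box.
\end{proof}

\section{Proof of Theorem \ref{unique} for projective spaces}\label{main}

The argument goes as follows. We give each orbit a weight, the product of the values of test functions at regularly spaced times. The total weight of $F^*$ is bounded below in terms of $\mu$. We then insert jumps between these times. By Proposition \ref{persist}, little weight is lost. After averaging over the jumps, the successive pieces of an orbit are joined by a smoothing operator, and Lemma \ref{closed} bounds the total weight in terms of $\nu$. Comparing the two bounds will give $\mu=\nu$.

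\subsection{The smoothing operator}

Take a smooth function $\zeta:X\to[0,1]$, equal to $1$ on $W$ and supported in $X\setminus\Sigma$. We decrease $\tau$ so that this support is at distance more than $2\tau$ from $\partial$. For a current $\Psi$, put
$$\Rcal\Psi=\int_\Ncal g^*(\zeta\Psi)\,dg.$$
Since $g\mapsto g(x)$ is a submersion, $\Rcal$ has a smooth kernel. It preserves positivity, and it transforms weak convergence of positive currents into uniform convergence.

Fix $\Theta_0$ and a convergent sequence, with limits $\nu$ and $T$, such that $\nu(1)\ge1$. So as to treat surfaces later by the same argument, we state separately the property of $\Rcal$ that we use.

\medskip\noindent{\bf Property (R).} {\it For every system of cells as in Section \ref{isolation} there is a constant $C_0$ such that the following holds. For all $\beta,\delta\in(0,1)$, one can choose $Z$, $J$, $\Mcal$, $W$, $\zeta$, the noise and constants $M,c>0$ so that $\hmu(\Mcal)>1-\beta$ and:

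(R1) if $\Psi$ is a positive closed $(s,s)$-current of mass $1$, then $\Rcal\Psi\le C_0\Theta$ for some $\Theta\in\Scal(M)$;

(R2) if $\Psi$ is closed and $0\le\Psi\le T$, then $\Rcal\Psi+c\,\omega^s\le(\|\Psi\|+\delta)\Theta$ for some $\Theta\in\Scal(M)$.}
\medskip

In case a) we take $\Theta_0=\omega^s$. Then $\nu_{m,n}=\mu_{m,n}$ and $\nu(1)=1$. Property (R) holds with $C_0=1$ and $c=\delta$. Indeed $\Rcal\Psi\le\int g^*\Psi\,dg$, and the latter is a smooth positive closed form, cohomologous to $\|\Psi\|\omega^s$, with $C^2$ norm $O(\|\Psi\|)$.

\begin{proposition}\label{inequality}
Assume Property (R). For all smooth functions $\psi,\psi':X\to[0,1]$ and all $t\in(0,1]$, we have, along the sequence,
$$\limsup\int\log\big(1+t\,\psi\cdot\psi'\circ f^\ell\big)\,d\mu\le\log\big(\nu(1)^2+t\,\nu(\psi)\nu(\psi')\big).$$
\end{proposition}

We begin the proof by fixing the constants. Let $0<\delta<1/10$. Choose $\epsilon$ so small that $\log(1+t\psi(x)\psi'(x'))$ varies by at most $\delta$ when $x$ and $x'$ move by at most $\epsilon$. Then choose the cells, which determine $C_0$. Take $C_1\ge1$ such that $C_0\|(f^p)^*\Theta_0\|\le C_1\lambda^p$ for all $p$. Put $C_2=4C_1^4$ and $\gamma=\delta/C_2$, and take $\beta$ with $3\beta\log(1/\gamma)\le\delta$. We now make the choices of Property (R), with $M$ so large that $\Theta_0\in\Scal(M)$.

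The mass of $(f^p)^*\Theta$ depends only on the class of $\Theta$. So by (R1), for all $\Theta\in\Scal(M)$ and $p\ge1$ there is $\Theta'\in\Scal(M)$ with
\begin{equation}\label{crude}
\Rcal\big((f^p)^*\Theta\big)\le C_1\lambda^p\,\Theta'.
\end{equation}
Moreover, if $(m,n)$ is far enough in the sequence, then for all $\Theta\in\Scal(M)$ and $\phi\in\{1,\psi,\psi'\}$ there is $\Theta'\in\Scal(M)$ with
\begin{equation}\label{sharp}
\Rcal\big((\phi\circ f^m)(f^\ell)^*\Theta\big)\le(\nu(\phi)+\delta)\lambda^\ell\,\Theta'.
\end{equation}
Indeed, from a sequence of counterexamples we could extract a limit $\Psi$ as in Lemma \ref{closed}. The left side divided by $\lambda^\ell$ would eventually be at most $\Rcal\Psi+c\,\omega^s$, and (R2) would give a contradiction.

We fix such a pair $(m,n)$, with $n\ge1$ and $\ell>8J$, and we put
$$A=\int\log(1+t\,\psi\cdot\psi'\circ f^\ell)\,d\mu,\qquad Q=(\nu(1)+\delta)^2+t(\nu(\psi)+\delta)(\nu(\psi')+\delta).$$
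Note that $Q\ge1$. It suffices to prove that $A\le\log Q+6\delta$.

\subsection{Lower bound for the total weight}

Let $L$ be large and $N_0=(2L+2)\ell$. Consider the times $u_i=N_0+i\ell$, for $1\le i\le2L+1$. The weight of a sequence $y$ is
$$w(y)=\prod_{i=1}^L\Big(1+t\,\psi(y_{u_{2i-1}+m})\,\psi'(y_{u_{2i}+m})\Big).$$
For a subset $U$ of $\{u_i\}$, let $e(U)=2L+1-\#U$ be the number of missing times. Let $U(\hx)$ be the set of those $u_i$ for which $\hf^{u_i}\hx\in\Mcal$.

The function $\frac1L\log\big(\gamma^{e(U(\hx))}w(\hx)\big)$ is at most $\log2$. By invariance of $\hmu$ and the choice of $\beta$, its integral is at least $A-\delta$. So the set $G$ where it is at least $A-2\delta$ has measure at least $\delta$.

Apply Lemma \ref{slices} to $G$, with a small $\eta'$. Let $F_U$ be the set of $y\in F^*$ such that $U(\hx(y))=U$. Since $w(y)\ge e^{-\delta L}w(\hx(y))$, we get
\begin{equation}\label{lower}
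\sum_U\gamma^{e(U)}\sum_{y\in F_U}w(y)\ge\lambda^Ne^{-2\eta'N}e^{(A-3\delta)L}.
\end{equation}

\subsection{Upper bound for the total weight}

We show that, with $C$ independent of $L$ and $U$,
\begin{equation}\label{upper}
\sum_{y\in F_U}w(y)\le Ce^{\delta L}\lambda^NQ^LC_2^{e(U)}.
\end{equation}
If $U$ is empty, this follows from $\#F\le C\lambda^N$ and $w\le2^L$. Otherwise write $U=\{v_0<\dots<v_p\}$. By Proposition \ref{persist}, the left side is at most
$$e^{\delta L}\int\sum_{y\in F_{\mathbf g}}w(y)\,d\mathbf g.$$

Call an index $i\le L$ \emph{complete} if $u_{2i-1}$, $u_{2i}$ and $u_{2i+1}$ belong to $U$. At most $2e(U)$ indices are incomplete. We bound their factors in $w$ by $2$, and we expand the product of the other factors. Apart from a power of $t$, each term has the form $\prod_{a<p}\phi_a(y_{v_a+m})$ with $\phi_a\in\{1,\psi,\psi'\}$. For such a term, put
$$\Lcal_a\Theta=(\phi_a\circ f^m)\,(f^{v_{a+1}-v_a})^*\Theta.$$

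Let $Y^-\subset\Gamma_{[0,v_0]}$ be defined by the first $k-s$ equations, and let $Y^+\subset\Gamma_{[v_p,N]}$ be defined by the last $s$. Let $S^-$ be the direct image of $[Y^-]$ by the last coordinate, and $S^+$ that of $[Y^+]$ by the first coordinate. These are cycles of dimensions $s$ and $k-s$. By Lemma \ref{degrees}, their masses are at most $C\lambda^{v_0}$ and $C\lambda^{N-v_p}$. We have
\begin{equation}\label{crofton}
\int\sum_{y\in F_{\mathbf g}}\prod_{a<p}\phi_a(y_{v_a+m})\,d\mathbf g\le\big\langle S^-,\ \Rcal\Lcal_0\Rcal\Lcal_1\cdots\Rcal\Lcal_{p-1}\Rcal S^+\big\rangle.
\end{equation}
To see this, insert in the sum the factors $\zeta(y_{v_a})$, which equal $1$ on $F_{\mathbf g}$. Fix all the jumps but the last. Then $f(y_{v_p-1})$ is a holomorphic function $h$ of the initial segment, on an open subset of $Y^-$. The elements of $F_{\mathbf g}$ give distinct points where $g_{v_p}\circ h$ meets $S^+$. By Sard's theorem, for almost every $g_{v_p}$ these intersections are transverse and occur at smooth points. Their counting measure, weighted by $\zeta(y_{v_p})$, thus has average at most $h^*\Rcal S^+$. Integrating successively over the other jumps gives \eqref{crofton}.

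Now $\Rcal S^+\le C\lambda^{N-v_p}\Theta_0$. We apply the operators $\Rcal\Lcal_a$ one after the other. We use \eqref{sharp} on the two intervals of each complete index. We use \eqref{crude} on the other intervals $[v_a,v_{a+1}]$, where $\phi_a=1$; there are at most $4e(U)$ of them. At the end, $\langle S^-,\Theta\rangle\le C\lambda^{v_0}$ for $\Theta\in\Scal(M)$. When we sum the terms of the expansion, each complete index contributes the factor $Q$. This proves \eqref{upper}.

Since $\sum_U(\gamma C_2)^{e(U)}=(1+\delta)^{2L+1}$, inequalities \eqref{lower} and \eqref{upper} give, as $L\to\infty$,
$$A\le\log Q+4\delta+2\log(1+\delta)+12\eta'\ell.$$
We let $\eta'$ tend to $0$. Proposition \ref{inequality} is proved. \qed

\subsection{End of the proof}\label{end}

In case a) we have $\nu(1)=1$. Divide the inequality of Proposition \ref{inequality} by $t$ and let $t$ tend to $0$. We obtain
\begin{equation}\label{correlation}
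\limsup\int\psi\cdot\psi'\circ f^\ell\,d\mu\le\nu(\psi)\nu(\psi').
\end{equation}
Taking $\psi'=1$ gives $\mu\le\nu$. Both are probabilities, so $\mu=\nu$. The measure $\nu$ was defined without reference to $\mu$, so there is at most one ergodic measure of maximal entropy. Almost every ergodic component of a measure of maximal entropy has maximal entropy, and uniqueness follows.

Applying \eqref{correlation} to $\psi'$ and to $1-\psi'$, we see that $\int\psi\cdot\psi'\circ f^\ell\,d\mu$ tends to $\mu(\psi)\mu(\psi')$ along every convergent sequence. Every sequence has a convergent subsequence. Hence $\mu$ is mixing and $\mu_{m,n}\to\mu$. With Proposition \ref{regular}, this proves case a). \qed

\section{The case of surfaces}

Here $k=2$, $s=1$ and $\lambda=d_1>d_2$. The map may have no algebraically stable model, and $X$ may have no automorphisms. We use the following results of S. Boucksom, C. Favre and M. Jonsson \cite{BFJ}.

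A Weil class $\xi$ is a family of classes $\xi_Y\in H^{1,1}(Y,\Rr)$, indexed by the smooth modifications $Y\to X$ and compatible with direct images. It is nef if all the $\xi_Y$ are nef. For nef Weil classes, $\xi_Y\cdot\xi'_Y$ decreases to a limit $\xi\cdot\xi'$. By the Hodge index theorem, two non-zero nef Weil classes with $\xi\cdot\xi'=0$ are proportional. As $d_1^2>d_2$, there are nef Weil classes $\theta^\pm$ with $\theta^+\cdot\theta^+=0$ and $\theta^+\cdot\theta^-=1$ such that, for every $\alpha\in H^{1,1}(X,\Rr)$ and every modification $\pi:Y\to X$,
$$\lambda^{-n}(f^n\circ\pi)^*\alpha\longrightarrow(\alpha\cdot\theta^-_X)\,\theta^+_Y.$$

Let $q\ge1$. By Proposition \ref{regular}, every ergodic measure of maximal entropy lifts to every modification. After replacing $X$ by one of them, we may assume that $\theta_X^+\cdot\theta_X^-<1+1/q$. We normalize so that $\theta^+_X\cdot\{\omega\}=1$. Let $\alpha$ be the sum of $\theta_X^+$ and a positive multiple of $\{\omega\}$, so small that $\alpha\cdot\theta_X^-\le1+1/q$. Take a K\"ahler form $\Theta_0$ in $\alpha$. For every convergent sequence we then have
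$$1\le\nu(1)=\alpha\cdot\theta_X^-\le1+1/q.$$

By Siu's theorem, a positive closed $(1,1)$-current $\Psi$ is the sum of a series of currents of integration on curves and of a positive closed current $\Psi^d$ which charges no curve.

\begin{lemma}\label{class}
If $\Psi$ is closed and $0\le\Psi\le T$, then $\{\Psi^d\}=\|\Psi^d\|\,\theta_X^+$.
\end{lemma}

\begin{proof}
On a surface, a positive closed current which charges no curve has a nef class \cite{De}. So the strict transforms $\Psi^d_Y$ define a nef Weil class $\xi$. On a modification $\pi:Y\to X$, let $T_Y$ be a cluster value of $\lambda^{-\ell}(f^\ell\circ\pi)^*\Theta_0$. Its class is $\nu(1)\theta_Y^+$, and it equals $T$ outside the exceptional curves. Hence $\Psi_Y^d\le T_Y$, and $\xi_Y\cdot\theta_Y^+\le\nu(1)\,\theta_Y^+\cdot\theta_Y^+$. In the limit $\xi\cdot\theta^+=0$, so $\xi$ is a multiple of $\theta^+$.
\end{proof}

\begin{lemma}\label{gluing}
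Property (R) holds for the noise by translations.
\end{lemma}

\begin{proof}
We glue local convolutions, as in \cite{De} and \cite{BK}. Let $\Psi$ be positive and closed, with bounded mass. Write $\Psi=\Xi+dd^cv$, with $\Xi$ harmonic and $\sup v=0$. Let $v_i=v*\varrho_r$ be the convolution in the $i$-th chart. In this chart, $\Xi+dd^cv_i=\Psi*\varrho_r+O(r)$. On the cell $P_i$ we have $\Rcal\Psi=(\zeta\Psi)*\varrho_r$.

\emph{Comparison of the charts.} Put $\mathrm m(x,R)=R^{-2}\int_{B(x,R)}\Psi\wedge\omega$. For fixed small $R$ and $r\to0$, we have
\begin{equation}\label{compare}
|v_i(x)-v_j(x)|\le C\,\mathrm m(x,R)+o(1)
\end{equation}
on $\overline B(z_i,2\epsilon)\cap\overline B(z_j,2\epsilon)$, uniformly in $x$ and $\Psi$, with $C$ depending only on the charts.

Indeed, after adding a smooth function we may assume that $v$ is psh near $x$. Let $\overline v(r)$ be its maximum on the ball of centre $x$ and radius $r$ in one chart, and let $R'$ be a small fixed multiple of $R$. By Jensen's formula, $\overline v(R')-\overline v(r)\le C_R+C\,\mathrm m(x,R)\log(R'/r)$. As $\overline v$ is convex in $\log r$, we get $\overline v(Dr)-\overline v(r)\le C_D\,\mathrm m(x,R)+o(1)$ for each $D>1$. The sub-mean value inequality at a point where $\overline v(r)$ is attained gives $0\le\overline v(r)-v_i(x)\le C(\overline v(3r)-\overline v(r))$. Balls in two charts are nested up to a fixed factor, and \eqref{compare} follows.

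\emph{Gluing.} Take smooth functions $\chi_i$ on $X$, with $\chi_i\ge1$ on $\overline{P_i}$ and $\chi_i=0$ outside $B(z_i,\epsilon)$. Take balls $B_i$ of centre $z_i$ and radii in $(\epsilon,2\epsilon)$. Let $a>0$ and $E\subset X$. Suppose that all the differences in \eqref{compare} are at most $a$ on $E$ and on the spheres $\partial B_i$.

Let $v'(x)$ be the regularized maximum, with parameter $a/2$, of the numbers $v_i(x)+3a\chi_i(x)$ for which $x\in B_i$. On $\partial B_i$ the $i$-th number is smaller than another one by at least $2a$. So $v'$ is smooth, with derivatives bounded independently of $\Psi$ for fixed $r$. For small $r$, the closed form
$$\Theta_1=\Xi+dd^cv'+C_\chi a\,\omega$$
is positive, where $C_\chi$ depends only on the $\chi_i$. Consider a point of $E\cap P_i$ where $\chi_i\ge\chi_j+1$ for all $j\ne i$. Near it $v'=v_i+3a\chi_i$, so $\Theta_1\ge\Psi*\varrho_r\ge\Rcal\Psi$ at this point.

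\emph{Proof of (R1).} For currents of mass $1$, the ratio $\mathrm m(x,R)$ is uniformly bounded. So we can take $E=X$ and a constant $a$ depending only on the charts. For each $i$, we glue with $\chi_i=2$ on $\overline{P_i}$ and $\chi_j\le1$ for $j\ne i$. The sum of the resulting forms dominates $\Rcal\Psi$. Its class is bounded in terms of the cells and their charts only. By adding a K\"ahler form we reach the class $C_0\alpha$, for a constant $C_0$ independent of $\beta$ and $\delta$. This proves (R1) for every $\zeta$ and all small $r$.

\emph{Proof of (R2).} The order of the choices matters. Start with a hypersurface $Z_0\supset I_f$ and a compact set $\Mcal_0$ of points which are $J_0$-regular for $Z_0$, with $\hmu(\Mcal_0)>1-\beta$. Let $E_0$ be a compact neighbourhood of $K(\Mcal_0,J_0)$ in $X\setminus\partial$. Choose the $\chi_i$ so that, on $E_0\cap P_i$, we have $\chi_i=2$ and $\chi_j\le1$ for $j\ne i$.

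Next take $\delta'>0$, small with respect to $\delta$ and $C_\chi$. By Siu's theorem there is a hypersurface $Z\supset Z_0$ such that $T'=\mathbf 1_{X\setminus Z}T$ has two properties. Its part carried by curves has mass less than $\delta'$. The set where its Lelong number is at least $\delta'$ is finite and contained in $Z$. We choose the spheres $\partial B_i$ disjoint from this finite set.

Take $J\ge J_0$ and a compact set $\Mcal\subset\Mcal_0$ of points which are $J$-regular for $Z$, still with $\hmu(\Mcal)>1-\beta$. Then $K(\Mcal,J)\subset K(\Mcal_0,J_0)\setminus Z$. Let $E\subset E_0\setminus Z$ be a compact neighbourhood of $K(\Mcal,J)$. Choose $W$ and $\zeta$, with $\zeta$ supported in the interior of $E$.

Now let $\Psi$ be closed with $0\le\Psi\le T$, and put $\Psi'=\mathbf 1_{X\setminus Z}\Psi\le T'$. Then $\Rcal\Psi=\Rcal\Psi'$, and this form vanishes outside $E$ for small $r$. On the compact set $E\cup\bigcup\partial B_i$, the ratio $\mathrm m(x,R)$ of $T'$ is at most $C\delta'$ if $R$ is small. The same is therefore true of $\Psi'$. So we can glue for $\Psi'$ with $a=C\delta'$, for all small $r$, independently of $\Psi$. We obtain $\Theta_1\ge\Rcal\Psi$ on $X$, and by Lemma \ref{class},
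$$\{\Theta_1\}=\|\Psi^d\|\,\theta_X^++O(\delta').$$
The class $\|\Psi\|\alpha-\|\Psi^d\|\theta_X^+$ is nef. So, for small $\delta'$, the class $(\|\Psi\|+\delta)\alpha-\{\Theta_1\}$ stays in a compact subset of the K\"ahler cone. It thus contains a form which is at least $c\,\omega$ and has bounded $C^2$ norm. Adding this form to $\Theta_1$ proves (R2).
\end{proof}

We can now conclude. Given any sequence $(m,n)$ tending to infinity, extract a subsequence which is convergent on each of the modifications chosen above, for $q=1,2,\dots$. Push the limit measures forward to the original surface, and let $\nu$ be a cluster value as $q\to\infty$. It is a probability which does not depend on $\mu$.

Proposition \ref{inequality} applies on each modification to the pull-backs of $\psi$ and $\psi'$. Letting $q$ tend to infinity, we obtain its conclusion on the original surface, with $\nu(1)=1$. The argument of Section \ref{end} then gives uniqueness and mixing. With Proposition \ref{regular}, this proves case b) of Theorem \ref{unique}. \qed

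\end{document}
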